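\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\PP{\mathbb P}\def\VV{\mathbb V}
\def\Cscr{\mathcal C}\def\Dscr{\mathcal D}\def\Fscr{\mathcal F}\def\Gscr{\mathcal G}
\def\Jscr{\mathcal J}\def\Kscr{\mathcal K}\def\Mscr{\mathcal M}\def\Oscr{\mathcal O}
\def\Pscr{\mathcal P}\def\Sscr{\mathcal S}\def\Vscr{\mathcal V}
\def\ss{\mathfrak s}
\def\NE{\overline{\operatorname{NE}}}
\def\Mov{\overline{\operatorname{Mov}}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\pt{\mathrm{pt}}\def\inst{\mathrm{inst}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\id}{id}
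\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{convention}[lemma]{Convention}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\title[Mori cones of toric Calabi--Yau hypersurfaces]{Rational curves and Mori cones of toric Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $Y$ be a smooth Calabi--Yau hypersurface of dimension at least three obtained from Batyrev's construction, and assume that all its divisor classes are toric. We show that the Mori cone of $Y$ is generated by rational curves. For a very general deformation of such a threefold we show that it is already generated by the classes with non-zero genus zero Gopakumar--Vafa invariant, and that the limiting directions of these classes generate the dual of the movable cone. The same results hold for every Calabi--Yau manifold whose mirror is an algebraic family with a conifold point. They follow from the fact that a period map without infinitesimal symmetries cannot be analytically continued out of the region where the Hodge form is positive.
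\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $Y$ be a Calabi--Yau manifold\footnote{For us this is a smooth connected complex projective variety with trivial canonical bundle and $H^1(\Oscr_Y)=H^2(\Oscr_Y)=0$.} of dimension $n\ge 3$ and let $\NE(Y)$ be its \emph{Mori cone}, the cone generated\footnote{The cone generated by a set is always understood to be the smallest \emph{closed} convex cone containing it.} by the classes of curves. If $Y$ is simply connected then one expects that rational curves suffice to generate $\NE(Y)$. Equivalently, a real divisor class which is non-negative on all rational curves should be nef.

Near a big class the nef cone is cut out by rational curves, by the cone theorem (see \cite{Kaw88,Wil92}). The difficulty is the rest of its boundary, which lies on the hypersurface $\alpha^n=0$. This part may a priori be curved or irrational, in which case there is no contraction to analyse. For threefolds there are results which, under additional hypotheses, produce at least one rational curve from a non-ample nef divisor \cite{DF,LS}. If $Y$ is an anticanonical divisor in a Fano manifold then Koll\'ar has shown that $\NE(Y)$ is the Mori cone of the ambient space (see the appendix to \cite{Bor}).

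In this paper we treat the hypersurfaces associated by Batyrev to reflexive polytopes \cite{Bat}. Here the anticanonical class of the ambient space is only nef and big, and the two Mori cones are in general different. The precise meaning of \emph{Batyrev hypersurface} is given in \S\ref{sec:batyrev}. Such a hypersurface is called \emph{favourable} if $H^2(Y,\RR)$ is spanned by restrictions of toric divisors.

\begin{theorem}[Corollary \ref{cor:toric}]\label{th:intro1}
Assume that $Y$ is deformation equivalent to a favourable Batyrev hypersurface of dimension $n\ge 3$. Then $\NE(Y)$ is generated by the classes of rational curves.
\end{theorem}

For threefolds string theory makes sharper predictions. Let $n_\beta$ be the genus zero Gopakumar--Vafa invariant of a curve class $\beta$. Let $\Mscr$ be the cone generated by the $\beta$ with $n_\beta\neq0$, and let $\Mscr_\infty$ be the cone generated by their limiting directions as $|\beta|\to\infty$. For a general complex structure it has been argued that $\Mscr$ is the Mori cone \cite[\S2.2]{Counting}, and that the dual of the closed movable cone $\Mov(Y)$, also known as the extended K\"ahler cone, is the so-called ``infinity cone'' \cite{AHR}, \cite[(2.24)]{GHMMR}. In loc.\ cit.\ these predictions are used to compute K\"ahler cones of Batyrev hypersurfaces.

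Suppose that an extremal contraction of a Calabi--Yau threefold maps a surface onto a curve of genus $g$. Then we call the class of its fibres a \emph{ruling of genus $g$}.

\begin{theorem}[Theorems \ref{th:mori3}, \ref{th:movable}, Proposition \ref{prop:toric}]\label{th:intro2}
Assume that $Y$ is deformation equivalent to a favourable Batyrev hypersurface of dimension three.
\begin{enumerate}
\item $\NE(Y)$ is generated by $\Mscr$ and the rulings of genus one on $Y$.
\item $\Mov(Y)^\vee$ is generated by $\Mscr_\infty$ and the rulings of positive genus on the minimal models of $Y$.
\end{enumerate}
In particular, if there are no rulings of positive genus then
\[
\NE(Y)=\Mscr\qquad\text{and}\qquad \Mov(Y)=\Mscr_\infty^\vee.
\]
\end{theorem}
\begin{remark}
By the work of Wilson \cite{Wil92,Wil99} the surfaces which give rise to rulings of positive genus disappear under a general deformation. So the last assertion applies when $Y$ is very general in its deformation space.

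In \cite{GHMMR} the infinity cone is defined using only the rays which themselves carry infinitely many non-zero invariants. This cone is contained in $\Mscr_\infty$. We do not prove that the two are equal, see \S\ref{sec:potent}.
\end{remark}

Toric geometry enters into the proofs only through the mirror theorem and the existence of a nodal mirror hypersurface. Let us say that $Y$ \emph{has an algebraic mirror} if some germ of its $J$-function is a germ of the period vector of a polarized variation of Hodge structure on an algebraic variety (Definition \ref{def:mirror}). Let $\Sscr$ be the set of curve classes which contribute to the $J$-function. The following result is what controls the hypersurface $\alpha^n=0$.

\begin{theorem}[Theorem \ref{th:positive}]\label{th:intro3}
Assume that $Y$ has an algebraic mirror and that $\Sscr$ spans $H_2(Y,\RR)$. Then $\alpha\mapsto \alpha^n$ is positive and log-concave on the interior of the cone dual to $\Sscr$.
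\end{theorem}

The spanning condition cannot be omitted, as is shown by an \'etale quotient of an abelian threefold (\S\ref{sec:example}). It may however be checked on the mirror.

\begin{proposition}[Proposition \ref{prop:conifold}]\label{prop:intro4}
If the monodromy group of an algebraic mirror of $Y$ contains an element $g$ with $\rk(g-1)=1$, then $\Sscr$ spans $H_2(Y,\RR)$.
\end{proposition}

We outline the proof of Theorem \ref{th:intro3}. The $J$-function converges far out along every direction $\alpha$ in the interior of the dual of $\Sscr$, whether or not $\alpha$ is ample. Along such a direction its Hodge norm is asymptotically a multiple of $\alpha^n$. So we have to know that $J$ remains a period vector wherever it can be continued. The spanning condition means that $J$ has no infinitesimal projective symmetries. This forces the algebraic coordinates of the mirror family to be algebraic over the differential invariants of $J$, and so they can be continued along with $J$ (Theorem \ref{th:continuation}).

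\begin{remark}
The idea that the algebraicity of the mirror moduli space should constrain the nef cone is due to Morrison \cite{Mor}. The physical analysis of the walls of the K\"ahler cone which underlies \cite{AHR,GHMMR} goes back to Witten \cite{Wit}. Working with jets and with the algebraic frame bundle of a flat connection is standard in the literature on Ax--Schanuel theorems, see e.g.\ \cite{MPT,BCFN}. For Hermitian symmetric variations of Calabi--Yau type, which our spanning condition excludes, see \cite{FL}.
\end{remark}

\subsection*{Comment on the hypotheses}
In the body of the paper we work with a subspace $N\subset H^2(Y,\RR)$, and the results hold in the following generality.
\begin{itemize}
\item Theorems \ref{th:intro1}, \ref{th:intro2}: any $Y$ satisfying the hypotheses of Theorem \ref{th:intro3}.
\item Theorem \ref{th:intro3}, Proposition \ref{prop:intro4}: any pair $(Y,N)$ as in \S\ref{sec:J}.
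\item For a Batyrev hypersurface which is not favourable we obtain that a \emph{toric} divisor class which is non-negative on all rational curves in $Y$ is nef on $Y$.
\end{itemize}
We make no claim about Calabi--Yau manifolds for which no mirror is known.

\section{Gromov--Witten notions}
\subsection{The $J$-function}\label{sec:J}
Throughout $Y$ is a Calabi--Yau manifold of dimension $n\ge3$ and $N\subset H^2(Y,\RR)$ is a rational subspace containing an ample class. We write $N_\ZZ$ for its lattice of integral classes. Curve classes are regarded as elements of the dual lattice $N_\ZZ^*\subset N^*$. Let $V=\bigoplus_{k=0}^nV^k$, with $V^k\subset H^{2k}(Y,\CC)$, be the $\CC$-algebra generated by $N$. We identify an element of $V$ with the corresponding multiplication operator on $V$. On all these vector spaces we fix norms.

For $0\ne\beta\in N_\ZZ^*$ put
\[
J_\beta=\sum_{d\mapsto\beta}\ev_*\left(\frac{[\overline M_{0,1}(Y,d)]^{\mathrm{vir}}}{1-\psi}\right),
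\]
where $d$ runs through the classes in $H_2(Y,\ZZ)$ with image $\beta$. The virtual dimension is $n-2$, so that $J_\beta\in H^{\ge4}(Y,\CC)$.

\begin{convention}\label{conv}
We assume that $J_\beta\in V$ for all $\beta$.
\end{convention}
By the hard Lefschetz theorem this is automatic if $n=3$ and $N=H^2(Y,\RR)$. For toric hypersurfaces it is part of Theorem \ref{th:iritani}. For $t\in N_\CC$ we write $q^\beta=e^{\pair t\beta}$. The (small) \emph{$J$-function}, with Givental's variable $z$ set equal to $1$, is
\begin{equation}\label{eq:J}
J(t)=e^t(1+\kappa(t)),\qquad \kappa(t)=\sum_{\beta\neq0} q^\beta J_\beta\in V^{\ge2}.
\end{equation}
It satisfies
\begin{equation}\label{eq:periodic}
J(t+2\pi iD)=e^{2\pi iD}J(t)\qquad(D\in N_\ZZ).
\end{equation}

\subsection{Cones and tubes}\label{sec:cones}
Put $\Sscr=\{\beta\mid J_\beta\ne0\}$. Let $\Mscr\subset N^*$ be the cone generated by $\Sscr$ and let $\Kscr\subset N$ be the interior of $\Mscr^\vee$. Every element of $\Sscr$ is a sum of classes of rational curves. In particular $\Kscr$ contains the ample classes in $N$.

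For an open convex set $\Cscr\subset N$ we put $T(\Cscr)=\{t\in N_\CC\mid -\Re t\in\Cscr\}$. Let $\Dscr$ be the interior of the convex set
\[
\Bigl\{\omega\in\Kscr\Bigm| \sum_\beta|J_\beta|e^{-\pair\omega\beta}<\infty\Bigr\}.
\]
Then $J$ is holomorphic on $T(\Dscr)$. Since $J\equiv 1+t$ modulo $V^{\ge2}$, the induced map $T(\Dscr)\to\PP(V)$ is an immersion.

Assume $\Dscr\neq\emptyset$. Then $|J_\beta|$ grows at most exponentially in $|\beta|$. For $\alpha\in\Kscr$ there is an $\epsilon>0$ such that $\pair\alpha\beta\ge\epsilon|\beta|$ on $\Sscr$. Hence $s\alpha\in\Dscr$ for $s\gg0$, and there is an $\epsilon'>0$ such that
\begin{equation}\label{eq:small}
\kappa(-s\alpha+ib)=O(e^{-\epsilon' s})\qquad\text{as $s\to\infty$, uniformly in $b\in N$.}
\end{equation}

\subsection{Algebraic mirrors}
Let $S$ be a smooth connected quasi-projective variety. By a \emph{variation} on $S$ we mean a polarized variation of integral Hodge structure $\VV$ whose smallest non-zero Hodge subbundle $\Fscr\subset\Vscr:=\VV\otimes\Oscr_S$ has rank one. The polarization yields a flat non-degenerate Hermitian form $h$ on $\VV_\CC$, which we normalize to be positive on $\Fscr$.

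\begin{definition}\label{def:mirror}
Let $M$ be a connected complex manifold. A holomorphic map $\Phi:M\to V-\{0\}$ is \emph{somewhere a period vector} if there exist a variation $\VV$ on some $S$, a non-empty connected subset $B\subset S$ which is open in the classical topology, a flat trivialization $\VV_\CC|B\cong V$ and a holomorphic submersion $\varsigma:B\to M$ such that
\[
\Fscr_s=\CC\,\Phi(\varsigma(s))\qquad\text{for all $s\in B$.}
\]
We say that $(Y,N)$ \emph{has an algebraic mirror} if $\Dscr\ne\emptyset$ and $J:T(\Dscr)\to V-\{0\}$ is somewhere a period vector.
\end{definition}
Using the trivialization we view $h$ as a Hermitian form on $V$, and the monodromy group of $\VV$ as a subgroup of $\GL(V)$. Note that $B$ may be arbitrarily small. No compatibility between the monodromy of $\VV$ and \eqref{eq:periodic} is required.

\section{Some Hodge theory}
In this section $V$ may be any finite dimensional complex vector space.

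\subsection{Reminder on variations of Hodge structure}
We use the following classical facts about a variation $\VV$ on $S$. The second and the third also hold after pullback along a holomorphic map.
\begin{enumerate}
\item[(H1)] The bundle $\Vscr$ has an algebraic structure for which the flat connection and the subbundle $\Fscr$ are algebraic \cite[Theorem 4.13]{Sch}.
\item[(H2)] If $\sigma$ is a local holomorphic generator of $\Fscr$ then $-\log h(\sigma,\sigma)$ is plurisubharmonic \cite{Gri}.
\item[(H3)] Consider a punctured disc with coordinate $w$ on which the monodromy is unipotent. If $\sigma$ is a section of $\Fscr$ which extends to a nowhere vanishing section of Deligne's canonical extension of $\Vscr$, then $h(\sigma,\sigma)\ge |\log|w||^{-k}$ for some $k$ and all small $w$ \cite[\S6]{Sch}, \cite[\S5]{CKS}.
\item[(H4)] $\VV_\CC$ is a direct sum of complex subvariations whose underlying local systems are irreducible \cite[Proposition 1.13]{Del}.
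\end{enumerate}

\subsection{Infinitesimal symmetries}
Let $M$ be a connected complex manifold and let $\Phi:M\to\PP(V)$ be holomorphic. An element $X\in\End(V)$ defines a vector field on $\PP(V)$. We call $X$ an \emph{infinitesimal symmetry} of $\Phi$ if this vector field lies in the image of $d\Phi$ at all points where $d\Phi$ has maximal rank. It suffices to check this on a non-empty open set of such points.

The infinitesimal symmetries form a linear subspace $\ss(\Phi)\subset\End(V)$ containing $\id$. It does not change if we restrict $\Phi$ to a connected open subset, or precompose it with a submersion. For $g\in\GL(V)$ we have
\begin{equation}\label{eq:conj}
\ss(g\Phi)=g\,\ss(\Phi)g^{-1}.
\end{equation}
We use the same notation for maps to $V-\{0\}$. If $\ss(\Phi)=\CC\id$ then the values of $\Phi$ span $V$, since any endomorphism which vanishes on their span is an infinitesimal symmetry.

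\subsection{Analytic continuation of period vectors}
Let $U$ be a connected complex manifold, let $H\subsetneq U$ be a closed analytic subset (possibly empty) and let $\tilde U$ be the universal cover of $U-H$. Let $L:\tilde U\to\GL(V)$ be a holomorphic map such that $\theta=L^{-1}dL$ descends to $U-H$. Then there is a homomorphism $\rho:\pi_1(U-H)\to\GL(V)$ with $L(\tau x)=\rho(\tau)L(x)$. Fix $0\ne v\in V$ and put $\Phi=Lv$.

\begin{theorem}\label{th:continuation}
Assume the following.
\begin{enumerate}
\item[(a)] The form $\theta$ is meromorphic on $U$. Its pullback to any holomorphic disc not contained in $H$ has at most simple poles, with nilpotent residues.
\item[(b)] The image of $\rho$ is generated by unipotent elements.
\item[(c)] The map $\tilde U\to\PP(V)$ induced by $\Phi$ is an immersion, and $\ss(\Phi)=\CC\id$.
\item[(d)] $\Phi$ is somewhere a period vector, with Hermitian form $h$.
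\end{enumerate}
Then $\rho$ preserves $h$, the function $h(\Phi,\Phi)$ is positive on $U-H$, and $-\log h(\Phi,\Phi)$ extends to a plurisubharmonic function on $U$.
\end{theorem}
\begin{proof}
Put $r=\dim U$ and let $S,\VV,B,\varsigma$ be as in Definition \ref{def:mirror}. We replace $S$ by a smooth connected locally closed subvariety of dimension $r$ which passes through a point of $B$ transversally to the fibre of $\varsigma$. After shrinking $B$ we may then assume that $\varsigma$ is an open embedding. Below we freely replace $S$ by dense Zariski open subsets and shrink $B$ accordingly. In particular, by (H1) we may assume that the local period maps $s\mapsto\Fscr_s\in\PP(V)$ are immersions. The rest of the proof has four steps.

\begin{enumerate}
\item\label{step1} \emph{Differential invariants on $S$.}
Put $G=\PGL(V)$ and let $\Jscr_k$ be the algebraic $G$-variety of $k$-jets of germs of $r$-dimensional submanifolds of $\PP(V)$. Let $\Pscr\to S$ be the $G$-torsor of projective frames $e:\PP(\Vscr_s)\cong\PP(V)$. Such a frame extends to a flat frame near $s$, in which $\Fscr$ traces out a germ of a submanifold of $\PP(V)$. Taking its $k$-jet defines a $G$-equivariant map
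\[
j_k:\Pscr\to\Jscr_k.
\]
This jet is computed by applying a linear lift of $e$ to the covariant derivatives of a local generator of $\Fscr$. So $j_k$ is algebraic by (H1).

By Lemma \ref{lem:finite} below we may fix $k$ such that $j_k$ is generically finite onto the closure $Z$ of its image. Put $K=\CC(Z)^G\subset\CC(\Pscr)^G=\CC(S)$. The minimal polynomial over $\CC(Z)$ of an element of $\CC(S)$ has $G$-invariant coefficients. Hence $\CC(S)$ is finite over $K$. So we may assume that there is a finite \'etale map $S\to S'$ to an affine variety with function field $K$.

\item \emph{Differential invariants on $U$.}
For $x\in\tilde U$ let $j(x)\in\Jscr_k$ be the $k$-jet of the immersion $\Phi$ at $x$. For $x\in\varsigma(B)$ we have $j(x)\in Z$, and hence this is true for all $x$. Let $a\in K$. Its domain of definition is a dense open $G$-invariant subset of $Z$. It meets $j(\varsigma(B))$ since $\Pscr|B$ is Zariski dense in $\Pscr$. Thus $a\circ j$ is a meromorphic function on $\tilde U$, and by $G$-invariance
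\[
a(j(x))=a(L(x)^{-1}j(x)).
\]
The jet on the right is represented by the vectors $L^{-1}\partial^I\Phi$ with $|I|\le k$. These are polynomial in the coefficients of $\theta$ and their derivatives. So by (a), $a\circ j$ descends to a meromorphic function $a_U$ on all of $U$. By construction its pullback to $B$ is $a\in\CC(S)$.

We apply this to a finite set of generators of $\CC[S']$. Let $\Sigma\subsetneq U$ be the union of $H$ and the polar sets of the resulting functions. We obtain a holomorphic map $U-\Sigma\to S'$ which on $B$ is compatible with $S\to S'$.

\item \emph{Continuation of $\varsigma^{-1}$.}
Let $U'$ be the connected component of $(U-\Sigma)\times_{S'}S$ which contains $B$. It is a finite covering of $U-\Sigma$ and it comes with a map $z:U'\to S$. Extend the flat trivialization of $z^*\VV_\CC$ from $B$ to the universal cover of $U'$. The equality $z^*\Fscr=\CC\Phi$ holds on $B$, and hence on all of this universal cover.

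Let $\mu$ be the monodromy of $z^*\VV$ and let $\tau\in\pi_1(U')$. By the above, all values of $\Phi$ are eigenvectors of $\mu(\tau)^{-1}\rho(\tau)$. The eigenvalue is constant by connectedness, and the values of $\Phi$ span $V$. So $\mu(\tau)^{-1}\rho(\tau)$ is a scalar. Its order divides $2\dim V$, because $\det\rho=1$ and $\det\mu=\pm1$. After replacing $U'$ by a finite covering we therefore have $\rho=\mu$ on $\pi_1(U')$. In other words $L$ defines an isomorphism of flat bundles on $U'$
\begin{equation}\label{eq:flatiso}
(V\otimes\Oscr_{U'},d+\theta)\cong z^*\Vscr
\end{equation}
which sends $v$ to a generator of $z^*\Fscr$.

The image of $\pi_1(U')$ in $\pi_1(U-H)$ has finite index. So every element in the image of $\rho$ has a positive power which preserves $h$. A unipotent element with this property preserves $h$ itself. By (b) it follows that $\rho$ preserves $h$. Hence $h(\Phi,\Phi)$ is a function on $U-H$. By \eqref{eq:flatiso} and (H2) it is positive on $U-\Sigma$, and $u=-\log h(\Phi,\Phi)$ is plurisubharmonic there.

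\item \emph{Extension across $\Sigma$.}
Consider a holomorphic disc in $U$ which meets $\Sigma$ only in its centre. After a base change $w\mapsto w^m$ the punctured disc lifts to $U'$. By (a) the monodromy of \eqref{eq:flatiso} on it is unipotent and the trivial bundle is the canonical extension. So (H3) gives $u\le k\log|\log|w||$ for some $k$. A subharmonic function on a punctured disc with this growth extends subharmonically over the centre.

A point of $\Sigma$ has a neighbourhood which is a closed polydisc $\Delta\times\Delta'$ with $\dim\Delta=1$ and $\Sigma\cap(\partial\Delta\times\Delta')=\emptyset$. Each disc $\Delta\times\{w'\}$ meets $\Sigma$ in a finite set. By the previous paragraph and the maximum principle, $u$ is bounded above on $(\Delta\times\Delta')-\Sigma$ by its maximum on $\partial\Delta\times\Delta'$. Hence $u$ extends to a plurisubharmonic function on $U$. The same bound shows that the continuous function $h(\Phi,\Phi)$ is positive on $\Sigma-H$.\qedhere
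\end{enumerate}
\end{proof}

It remains to supply the lemma used in step \eqref{step1}.
\begin{lemma}\label{lem:finite}
For $k\gg0$ the map $j_k$ is generically finite onto its image.
\end{lemma}
\begin{proof}
We have $\Pscr|B=G\times B$. Fix $s\in B$. It suffices to show that $dj_k$ is injective at $(1,s)$ for large $k$. The kernels decrease with $k$, so we have to show that a tangent vector $(X,\xi)$ which lies in all of them is zero.

Let $(g_\epsilon,s_\epsilon)$ be a path with this tangent vector and identify $B$ locally with its image in $\PP(V)$. In suitable coordinates $(x,y)$ on $\PP(V)$ the submanifold $g_\epsilon B$ is a graph $y=f_\epsilon(x)$. If $x_\epsilon$ is the $x$-coordinate of $g_\epsilon s_\epsilon$ then $j_k(g_\epsilon,s_\epsilon)$ has coordinates $x_\epsilon$ and $(\partial^If_\epsilon)(x_\epsilon)$ for $|I|\le k$. Differentiating at $\epsilon=0$ we find that $\dot x=0$ and that $\dot f$ vanishes to infinite order at $x_0$. Hence $\dot f=0$, which means that $X$ is tangent to $B$. By (c) we get $X=0$, and then $\dot x=0$ gives $\xi=0$.
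\end{proof}

\section{Hodge theory of the $J$-function}
In this section we assume that $(Y,N)$ has an algebraic mirror, and we put $\ss=\ss(J)$.

\subsection{Symmetries of the $J$-function}
\begin{lemma}\label{lem:symmetries}
The space $\ss$ is stable under conjugation by the unipotent group $\exp(N_\CC)$. The invariant elements of $\ss$ are precisely the operators $c+D$ where $c\in\CC$ and where $D\in N_\CC$ is orthogonal to $\Sscr$.
\end{lemma}
\begin{proof}
By \eqref{eq:periodic} and \eqref{eq:conj} $\ss$ is stable under $\exp(2\pi iN_\ZZ)$, which is Zariski dense in $\exp(N_\CC)$. Since $N$ generates $V$, an invariant endomorphism of $V$ is multiplication by some $x=x_0+x_1+x_{\ge2}\in V$. It belongs to $\ss$ if and only if for every $t$ there are $c\in\CC$ and $D\in N_\CC$ with $xJ=cJ+\partial_DJ$ at $t$. After multiplication by $e^{-t}$ this reads
\[
x(1+\kappa)=(c+D)(1+\kappa)+\partial_D\kappa.
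\]
In degrees $0$ and $1$ we find $c=x_0$ and $D=x_1$. What remains is the identity $x_{\ge2}(1+\kappa)=\partial_{x_1}\kappa$. Comparing Fourier coefficients we see that it holds if and only if $x_{\ge2}=0$ and $\pair{x_1}\beta J_\beta=0$ for all $\beta$.
\end{proof}

\begin{corollary}\label{cor:nosym}
If $\Sscr$ spans $N^*$ then $\ss=\CC\id$.
\end{corollary}
\begin{proof}
Otherwise the traceless elements of $\ss$ form a non-zero representation of a unipotent group. It contains a non-zero invariant vector, contradicting Lemma \ref{lem:symmetries}.
\end{proof}

\subsection{Conifold monodromy}
\begin{proposition}\label{prop:conifold}
Assume that the monodromy group $\Gamma$ of the mirror contains an element $g$ with $\rk(g-1)=1$. Then $\Sscr$ spans $N^*$.
\end{proposition}
\begin{proof}
By \eqref{eq:periodic} the span of the values of $J$ is an ideal in $V$. It contains a unit, so it is equal to $V$. As $\Fscr$ has rank one, it lies in one of the summands in (H4). It follows that $V$ is an irreducible representation of $\Gamma$. Furthermore $\ss$ is also the space of infinitesimal symmetries of the period map from the universal cover of $S$ to $\PP(V)$. So by \eqref{eq:conj} it is stable under conjugation by $\Gamma$.

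Assume that $0\ne D\in N$ is orthogonal to $\Sscr$. Then $D\in\ss$. If $D$ commuted with all conjugates $g'$ of $g$ then it would preserve the lines $\operatorname{im}(g'-1)$. Being nilpotent it would kill them, which is impossible since they span $V$ by irreducibility. Hence for some conjugate $g'$
\[
g'Dg'^{-1}-D=[g'-1,D]\,g'^{-1}
\]
is a non-zero element of $\ss$ of rank at most two.

The elements of rank at most two thus define a non-empty closed subset of $\PP(\ss)$, and this subset is stable under $\exp(N_\CC)$. By Borel's fixed point theorem and Lemma \ref{lem:symmetries} there is a non-zero operator $c+D'$ of rank at most two. Since $\dim V\ge n+1$ we have $c=0$. Let $\alpha\in N$ be ample. By the Hodge index theorem the form $(x,y)\mapsto xy\alpha^{n-2}$ is non-degenerate on $N_\CC$. Choose $D''$ such that $D'D''\alpha^{n-2}\ne0$. Then
\[
D',\ D'\alpha,\ \dots,\ D'\alpha^{n-2},\ D'D''\alpha^{n-2}
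\]
are non-zero elements of different degrees in the image of $D'$. So $\rk D'\ge n\ge3$, a contradiction.
\end{proof}

\subsection{The large radius limit}
\begin{theorem}\label{th:positive}
Assume that $(Y,N)$ has an algebraic mirror and that $\Sscr$ spans $N^*$. Then $\alpha^n>0$ for all $\alpha\in\Kscr$, and $\log(\alpha^n)$ is concave on $\Kscr$.
\end{theorem}
\begin{proof}
We apply Theorem \ref{th:continuation} with $U=T(\Dscr)/2\pi iN_\ZZ$, $H=\emptyset$, $v=1$ and with $L(t)$ being multiplication by the unit $J(t)\in V$. Conditions (a) and (b) follow from \eqref{eq:periodic}, and (c) from Corollary \ref{cor:nosym}. We find that $h$ is invariant under $\exp(2\pi iN_\ZZ)$, that $h(J,J)>0$, and that $u=-\log h(J,J)$ is plurisubharmonic.

The invariance of $h$ means that the elements of $N$ are self-adjoint. Thus
\begin{equation}\label{eq:ell}
h(x,y)=\ell(x\bar y)
\end{equation}
for the real linear form $\ell=h(-,1)$ on $V$. On $V^n$ we have $\ell=c\int_Y$ for some $c\in\RR$. Here $c\ne0$, for otherwise $V^n$ would be in the radical of $h$. Put $c'=(-2)^nc/n!$. For $\alpha\in\Kscr$ and $t=-s\alpha+ib$ we obtain from \eqref{eq:small}
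\begin{equation}\label{eq:asymptotic}
h(J,J)=\ell\bigl(e^{-2s\alpha}(1+\kappa)(1+\bar\kappa)\bigr)=c's^n\alpha^n+O(s^{n-1}),
\end{equation}
uniformly in $b$. Taking $\alpha$ ample shows that $c'>0$. Hence $\alpha^n\ge0$ on $\Kscr$.

The function
\begin{equation}\label{eq:phi}
\varphi(\omega)=\max_{b\in N}u(-\omega+ib)
\end{equation}
defines a plurisubharmonic function on $T(\Dscr)$ which does not depend on $\Im t$. It is therefore convex. By \eqref{eq:asymptotic}
\[
\lim_{s\to\infty}\bigl(\varphi(s\alpha)+n\log s\bigr)=-\log(c'\alpha^n)\in\RR\cup\{+\infty\}.
\]
So the right hand side is convex on $\Kscr$. It is finite on a dense subset of the open convex set $\Kscr$, and hence it is finite everywhere.
\end{proof}

\section{Rational curves and the Mori cone}
\begin{theorem}\label{th:rational}
Assume that $(Y,N)$ has an algebraic mirror and that $\Sscr$ spans $N^*$. Then a class in $N$ which is non-negative on all rational curves in $Y$ is nef. In particular, if $N=H^2(Y,\RR)$ then $\NE(Y)$ is generated by rational curves.
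\end{theorem}
\begin{proof}
Let $\Kscr'$ be the interior of the cone of classes in $N$ which are non-negative on all rational curves. It contains the ample classes in $N$ and it is contained in $\Kscr$. We have to show that all its elements are ample. If not, then by convexity $\Kscr'$ contains a class $\alpha$ which is nef but not ample. By Theorem \ref{th:positive} we have $\alpha^n>0$. By Lemma \ref{lem:cone} below there is a rational curve on which $\alpha$ vanishes. The class of this curve is non-zero in $N^*$, so this contradicts the fact that $\alpha$ is an interior point.
\end{proof}

Here we needed a standard consequence of the cone theorem.
\begin{lemma}\label{lem:cone}
Let $\alpha\in H^2(Y,\RR)$ be nef but not ample, with $\alpha^n>0$. Then $\alpha^\perp\cap\NE(Y)\ne0$. Every extremal ray of this face is spanned by a rational curve and has a birational contraction.
\end{lemma}
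\begin{proof}
The face is non-zero by Kleiman's criterion. Since $\alpha$ is big, it is the sum of an ample class and the class of an effective $\QQ$-divisor $E$. For small rational $\epsilon>0$ the pair $(Y,\epsilon E)$ is klt, and $K_Y+\epsilon E$ is negative on the non-zero elements of the face. Now apply the cone and contraction theorem \cite[Theorem 3.7]{KM}. The contraction is birational because the big class $\alpha$ is pulled back from its target.
\end{proof}

\section{Hypersurfaces in toric varieties}\label{sec:batyrev}
\subsection{Batyrev hypersurfaces and their mirrors}
Let $P\subset\RR^{n+1}$ be a reflexive polytope with $n\ge 3$. We assume that $A=P\cap\ZZ^{n+1}$ generates $\ZZ^{n+1}$. Let $X$ be a projective simplicial toric variety whose fan refines the fan over the faces of $P$ and has its ray generators in $A$. Let $Y\subset X$ be a general anticanonical hypersurface. We call $Y$ a \emph{Batyrev hypersurface} if it does not meet the singular locus of $X$. For $n=3$ this is automatic if all non-zero elements of $A$ are used as rays \cite{Bat}. We let $N$ be the image of $H^2(X,\RR)$ in $H^2(Y,\RR)$. Then $V$ is the image of $H^*(X,\CC)$.

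Let $S\subset(\CC^*)^A$ be the set of Laurent polynomials $f=\sum_{a\in A}c_ax^a$ on which the principal $A$-determinant \cite[Chapter 10]{GKZ} does not vanish. For $f\in S$ the hypersurface $f^{-1}(0)\subset(\CC^*)^{n+1}$ has a compactification $\check Y_f$ which is a Calabi--Yau orbifold. Its holomorphic volume form $\Omega_f$ is the residue of $f^{-1}\,d\log x_0\wedge\dots\wedge d\log x_n$. We use the mirror theorem of Givental \cite{Giv} in the form given to it by Iritani.

\begin{theorem}[{\cite[Proposition 2.4, \S6]{Iri}}]\label{th:iritani}
Let $Y$ be a Batyrev hypersurface. Then Convention \ref{conv} holds and $\Dscr\ne\emptyset$. There is a variation $\VV$ on $S$ (the ``residual'' variation) such that $\VV_{\QQ,f}\subset H^n(\check Y_f,\QQ)$ and $\Fscr_f=\CC\,\Omega_f$. Near the large complex structure limit $\VV$ is isomorphic to the pullback of the ambient A-model variation of $Y$ along the mirror map $\varsigma$.
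\end{theorem}
In the flat trivialization of the A-model variation given by the fundamental solution of the quantum differential equation, the smallest Hodge subbundle is spanned by $J$ (see \cite[\S2.3]{Iri}). The leading term of $\varsigma$ is a surjective linear function of the $\log c_a$, so $\varsigma$ is a submersion near the limit. Thus Theorem \ref{th:iritani} says in particular that $\VV$ is an algebraic mirror of $(Y,N)$.

\subsection{A nodal mirror hypersurface}
\begin{proposition}\label{prop:toric}
If $Y$ is a Batyrev hypersurface then $(Y,N)$ has an algebraic mirror and $\Sscr$ spans $N^*$.
\end{proposition}
\begin{proof}
We verify the hypothesis of Proposition \ref{prop:conifold}. Consider $W=\sum_{a\in A-\{0\}}c_ax^a$ with all $c_a>0$. Since $0$ is an interior point of $P$, the restriction of $W$ to $\RR_{>0}^{n+1}$ is proper, and in logarithmic coordinates it has positive definite Hessian. So it has a unique critical point $p$, which is a non-degenerate minimum. Put $\lambda_0=W(p)$.

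The polynomial $W-\lambda_0$ lies on the $A$-discriminantal variety, which is an irreducible proper subvariety of $\CC^A$. As the $c_a$ vary these polynomials form a graph over $\RR_{>0}^{A-\{0\}}$. Hence the discriminantal variety is a hypersurface, in which they are Zariski dense. Since $A$ contains $0$ and generates $\ZZ^{n+1}$, the monomials in $A$ embed the torus in projective space. By biduality \cite[Chapter 1, Theorem 1.5]{GKZ} it follows that for general positive $c_a$ the point $p$ is the only singular point of $W^{-1}(\lambda_0)$. We may also assume that $W$ is non-degenerate along all proper faces of $P$, a condition which does not involve the constant term.

The loop $W-\lambda$, $|\lambda-\lambda_0|=\epsilon$, lies in $S$ for small $\epsilon$. Its monodromy on $H^n(\check Y_f,\QQ)$, where $f=W-\lambda_0-\epsilon$, is the Picard--Lefschetz transformation $g(x)=x\pm\pair x\delta\delta$. The vanishing cycle $\delta$ is the sphere $f^{-1}(0)\cap\RR^{n+1}_{>0}$. On this sphere $\Omega_f$ is a nowhere vanishing real form, so $\pair{\Omega_f}\delta\ne0$. Hence $\delta\ne0$ and $g\,\Omega_f\ne\Omega_f$. So the restriction of $g-1$ to $\VV_{\CC,f}$ has rank one.
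\end{proof}

\begin{corollary}\label{cor:toric}
Let $Y$ be a Batyrev hypersurface. A class in $N$ which is non-negative on all rational curves in $Y$ is nef. If $Y$ is favourable and $Y'$ is a Calabi--Yau manifold deformation equivalent to $Y$ (through smooth projective families), then $\NE(Y')$ is generated by rational curves.
\end{corollary}
\begin{proof}
Combine Proposition \ref{prop:toric} with Theorem \ref{th:rational}. For the last claim note that for $N=H^2(Y,\RR)$ the hypotheses of that theorem only involve the cohomology ring and the Gromov--Witten invariants.
\end{proof}

\section{Threefolds: Gopakumar--Vafa invariants vs birational geometry}\label{sec:three}
{\it In this section $n=3$ and $N=H^2(Y,\RR)$. We assume that $(Y,N)$ has an algebraic mirror and that $\Sscr$ spans $N^*$.} The facts (F1)--(F4) about threefolds which we use are listed in Appendix \ref{sec:reminder}.

\subsection{Gopakumar--Vafa invariants}
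We have $V=\CC\oplus N_\CC\oplus N_\CC^*\oplus\CC\,\pt$. Let $N_\beta$ be the genus zero Gromov--Witten invariant of $\beta$. By the divisor and dilaton equations $J_\beta=N_\beta(\beta-2\,\pt)$. The Gopakumar--Vafa invariants are defined by
\[
F_\inst:=\sum_\beta N_\beta q^\beta=\sum_\beta n_\beta\Li_3(q^\beta).
\]
They are integers \cite{IP}. We obtain
\begin{equation}\label{eq:kappa3}
\kappa=dF_\inst-2F_\inst\,\pt=\sum_\beta n_\beta\bigl(\Li_2(q^\beta)\,\beta-2\Li_3(q^\beta)\,\pt\bigr).
\end{equation}
Put $\Gscr=\{\beta\mid n_\beta\ne0\}$. A ray meets $\Gscr$ if and only if it meets $\Sscr$, so $\Gscr$ generates $\Mscr$.

\subsection{The Mori cone}
\begin{theorem}\label{th:mori3}
$\NE(Y)$ is generated by $\Gscr$ and the rulings of genus one on $Y$.
\end{theorem}
\begin{proof}
Let $\Kscr'\subset\Kscr$ be the interior of the dual of the cone generated by these classes. If the theorem is false then $\Kscr'$ contains a nef class $\alpha$ which is not ample. By Theorem \ref{th:positive} and Lemma \ref{lem:cone} there is an extremal ray $R\subset\alpha^\perp$ with a birational contraction. Since $\alpha\in\Kscr'$, the ray $R$ contains neither an element of $\Gscr$ nor a ruling of genus one. By (F1) and (F3) it must be of type II. If $E$ is the exceptional divisor then (F2) gives
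\[
(\alpha+xE)^3=\alpha^3+x^3E^3\qquad\text{with $E^3>0$.}
\]
The logarithm of this function is strictly convex for small $x>0$. This contradicts Theorem \ref{th:positive}.
\end{proof}

\subsection{Continuation across walls}
Let $\Mscr_\infty$ be the cone generated by the limits of the convergent sequences $\beta_k/|\beta_k|$ with $\beta_k\in\Gscr$ and $|\beta_k|\to\infty$. Let $\Kscr_\infty$ be the interior of $\Mscr_\infty^\vee$. On a compact subset of $\Kscr_\infty$ we have $\pair\alpha\beta\ge\epsilon|\beta|$ for some $\epsilon>0$ and all but finitely many $\beta\in\Gscr$. So the \emph{walls} $\beta^\perp$, $\beta\in\Gscr$, are locally finite in $\Kscr_\infty$, and
\begin{equation}\label{eq:vol}
\vol(\alpha)=\alpha^3-\sum_{\pair\alpha\beta<0}n_\beta\pair\alpha\beta^3
\end{equation}
is a continuous piecewise cubic function on $\Kscr_\infty$. By (F1) the cone $\Kscr_\infty$, its walls and the function $\vol$ do not change if we replace $Y$ by a flop.

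Let $\Dscr_\infty$ be the interior of $\{\omega\in N\mid\sum_\beta|n_\beta|e^{-\pair\omega\beta}<\infty\}$. This is a convex set, and it contains $\Dscr$ by M\"obius inversion. In particular $|n_\beta|$ grows at most exponentially. So for $\alpha\in\Kscr_\infty$ we have $s\alpha\in\Dscr_\infty$ when $s\gg0$. Put
\[
U=T(\Dscr_\infty)/2\pi iN_\ZZ,\qquad H=\bigcup_{\beta\in\Gscr}\{q^\beta=1\}\subset U.
\]
As the $n_\beta$ are integers, locally on $U$ we have $|q^\beta|\le1/2$ for all but finitely many $\beta\in\Gscr$. Thus $H$ is a closed analytic subset, and $F_\inst$ and $J$ continue to the universal cover of $U-H$. We let $\ell$ and $c$ be as in the proof of Theorem \ref{th:positive}. Since $c'=-4c/3$ is positive we have $c<0$. As $\kappa\bar\kappa=0$ for degree reasons, \eqref{eq:ell} gives
\begin{equation}\label{eq:norm3}
h(J,J)=\ell\bigl(e^{2\Re t}(1+\kappa+\bar\kappa)\bigr).
\end{equation}

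\begin{proposition}\label{prop:walls}
The function $h(J,J)$ is single valued and positive on $U-H$, and $u=-\log h(J,J)$ extends to a plurisubharmonic function on $U$.
\end{proposition}
\begin{proof}
Put $F=t^3/6+F_\inst$, so that $J=1+t+dF+(\pair t{dF}-2F)\,\pt$. For $D\in N_\CC$ and $\beta\in N^*_\CC$ define
\[
L(1)=J,\qquad L(D)=\partial_DJ,\qquad L(\beta)=\beta+\pair t\beta\pt,\qquad L(\pt)=\pt.
\]
The operator $L$ is unitriangular. A direct computation shows that $\theta=L^{-1}dL$, evaluated on a tangent vector $D'$, is given by
\[
1\mapsto D',\qquad D\mapsto\partial_D\partial_{D'}dF,\qquad \beta\mapsto\pair{D'}\beta\pt,\qquad \pt\mapsto0.
\]
In other words
\begin{equation}\label{eq:theta}
\theta=dt-\sum_\beta n_\beta\,d\log(1-q^\beta)\,E_\beta,
\end{equation}
where $E_\beta$ sends $D\in V^1$ to $\pair D\beta\beta$ and vanishes in the other degrees. This form is single valued and has logarithmic poles. Its coefficients raise the degree by one, so all its residues along discs are nilpotent. This is condition (a) of Theorem \ref{th:continuation}.

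The group $\pi_1(U-H)$ is generated by the loops in $T(\Dscr)/2\pi iN_\ZZ$ and by conjugates of small loops around $H$. The former have monodromy $e^{2\pi iD}$ and the latter have unipotent monodromy by (a). This gives (b). Conditions (c) and (d) hold as before, and we conclude by Theorem \ref{th:continuation} with $v=1$.
\end{proof}

We draw three consequences.
\begin{lemma}\label{lem:vol}
The function $\vol$ is non-negative and log-concave on $\Kscr_\infty$. In particular the set where it is positive is convex.
\end{lemma}
\begin{proof}
Let $\alpha\in\Kscr_\infty$ lie on no wall and put $t=-s\alpha+ib$, with $b$ in a bounded fundamental domain for $2\pi N_\ZZ$. For general $b$ we may reach $t$ from $T(\Dscr)$ by a path with constant imaginary part which avoids $H$. This gives the principal branches of the polylogarithms in \eqref{eq:kappa3}. The terms with $\pair\alpha\beta>0$ have an exponentially small sum. For each of the finitely many terms with $y=-\pair\alpha\beta>0$ we have
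\[
\Li_k(q^\beta)=-(sy)^k/k!+O(s^{k-1})\qquad(k=2,3).
\]
Its contribution to \eqref{eq:norm3} is therefore
\[
2c\,n_\beta\left(-2sy\,\frac{(sy)^2}2+2\,\frac{(sy)^3}6\right)+O(s^2)=c's^3n_\beta y^3+O(s^2).
\]
Hence $h(J,J)=c's^3\vol(\alpha)+O(s^2)$. This is uniform in $b$, so by continuity it holds for all $b$. The function $\varphi$ of \eqref{eq:phi} is convex on $\Dscr_\infty$ by Proposition \ref{prop:walls}. As in the proof of Theorem \ref{th:positive} we deduce that $\vol\ge0$ and
\[
\vol(\lambda\alpha+(1-\lambda)\alpha')\ge\vol(\alpha)^\lambda\vol(\alpha')^{1-\lambda}\qquad(0<\lambda<1)
\]
whenever the classes involved lie on no wall. The general case follows by continuity.
\end{proof}

\begin{lemma}\label{lem:sign}
Let $\eta\in N_\ZZ^*$ be primitive and assume that $\eta^\perp$ meets $\Kscr_\infty$. Then only finitely many $n_{k\eta}$, $k\ge1$, are non-zero, and
\[
\sum_{d\mid k}k^2n_{k\eta}\ge0\quad\text{for every $d\ge1$},\qquad\qquad\sum_kk^3n_{k\eta}\ge0.
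\]
\end{lemma}
\begin{proof}
The finiteness is clear from the definition of $\Kscr_\infty$. Let $\zeta$ be a root of unity of order $d$ and let $m$ be the first sum. Assume $m\neq0$. Choose a point $p$ of $\{q^\eta=\zeta\}\subset U$ which lies on no other component of $H$. Near a lift of $p$ put $w=\pair t\eta-\log\zeta$, with the logarithm chosen such that $w(p)=0$.

The third derivative of $\Li_3(e^x)$ is $e^x/(1-e^x)$. So near $x=0$ every branch of it is the sum of $-\frac12x^2\log x$ and a holomorphic function. Modulo holomorphic functions we therefore have near $p$
\[
F_\inst\equiv-\tfrac m2w^2\log w,\qquad \kappa\equiv-mw\log w\,(\eta-w\,\pt).
\]
Since $\Re\pair t\eta=\Re w$ we have $\ell(e^{2\Re t}(\eta-w\,\pt))=\ell(\eta)+c\bar w$. By \eqref{eq:norm3}
\[
h(J,J)=h_0-2m\,\ell(\eta)\Re(w\log w)-2mc\,|w|^2\log|w|
\]
with $h_0$ real analytic near $p$. The left hand side is single valued, so $\ell(\eta)=0$. Moreover $h_0(p)>0$, because $u$ is locally bounded above. The first derivatives of $h(J,J)$ are bounded near $p$. So on a disc through $p$ with coordinate $w$ we get
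\[
0\le\partial_w\partial_{\bar w}u=\frac{2mc}{h(J,J)}\log|w|+O(1).
\]
As $c<0$ it follows that $m>0$. This proves the first inequality. The second one is obtained by summing it over all roots of unity $\zeta$.
\end{proof}

\begin{lemma}\label{lem:rankone}
If $\dim N=1$ then $\Gscr$ is infinite.
\end{lemma}
\begin{proof}
Otherwise \eqref{eq:theta} is a rational form on the projective $q$-line, with simple poles and nilpotent residues. Theorem \ref{th:continuation} then applies with $U=\PP^1$. It shows that $u$ is subharmonic on $\PP^1$ and hence constant. This contradicts \eqref{eq:asymptotic}.
\end{proof}

\subsection{The movable cone}
We identify the spaces of divisor classes of all minimal models of $Y$ with $N$.
\begin{theorem}\label{th:movable}
$\Mov(Y)^\vee$ is generated by $\Mscr_\infty$ and the rulings of positive genus on the minimal models of $Y$.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:rankone} we may assume $\dim N\ge2$. Let $\Cscr$ be the cone generated by the classes in the statement. The ample cone of every minimal model is contained in $\Kscr_\infty$, because $\Kscr_\infty$ is invariant under flops. A ruling is non-negative on movable divisors since its curves cover a surface. By (F4) we get $\Mov(Y)\subset\Cscr^\vee$.

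For the converse let $\Kscr'\subset\Kscr_\infty$ be the interior of $\Cscr^\vee$. Let $\alpha_0$ be ample and $\alpha_1\in\Kscr'$, both very general. Then the segment $[\alpha_0,\alpha_1]\subset\Kscr'$ lies in no rational hyperplane and meets no rational subspace of codimension two. It suffices to show that $\alpha_1$ is nef on some minimal model.

We move along the segment from $\alpha_0$ to $\alpha_1$. Suppose that at a point $\alpha\ne\alpha_1$ we reach the boundary of the ample cone of a minimal model $Y'$. We analyse this point in four steps, computing all intersection numbers on $Y'$.
\begin{enumerate}
\item \emph{We have $\alpha^3>0$.} There is at most one wall through $\alpha$. We compute $\vol$ by applying \eqref{eq:vol} to $Y'$. Near $\alpha$ it is given by the cubic form of $Y'$, except that beyond the wall (if there is one) a multiple of the cube of a linear form is subtracted. By the Hodge index theorem the cubic form of $Y'$ is not a multiple of such a cube. So $\vol$ is non-zero on a dense subset of a neighbourhood of $\alpha$. By Lemma \ref{lem:vol} we get $\alpha^3=\vol(\alpha)>0$.

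Since $\alpha^\perp$ contains at most one rational line, Lemma \ref{lem:cone} shows that $\alpha^\perp\cap\NE(Y')$ is a single ray $R$ with a birational contraction. Let $\eta$ be its primitive generator. By (F1) the invariants $n_{k\eta}$ of $Y'$ are the invariants of $Y$ along $\eta$ or along $-\eta$. So they satisfy the inequalities of Lemma \ref{lem:sign}.

\item \emph{$R$ is not of type II.} Otherwise let $E$ be the exceptional divisor. For small $x>0$ we find from (F2)
\[
\vol(\alpha+xE)=\alpha^3+x^3\Bigl(E^3+|\pair E\eta|^3\sum_kk^3n_{k\eta}\Bigr).
\]
The coefficient of $x^3$ is positive by Lemma \ref{lem:sign}. This contradicts the log-concavity of $\vol$.

\item \emph{$R$ is not of type III.} Otherwise let $\gamma=d\eta$ be its ruling. It has genus zero because $\alpha\in\Kscr'$. By (F3) we have $\sum_{d\mid k}k^2n_{k\eta}=-2d^2$, which contradicts Lemma \ref{lem:sign}.

\item \emph{The segment continues into the ample cone of a flop.} We now know that $R$ is of type I. By (F1) $\alpha$ lies on a wall. Let $Y''$ be the flop of $R$. The class $\alpha$ is nef and big on $Y''$, and by Lemma \ref{lem:cone} $\alpha^\perp\cap\NE(Y'')$ is the ray spanned by $-\eta$. The direction of the segment is positive on $-\eta$. By Kleiman's criterion the points just beyond $\alpha$ are ample on $Y''$.
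\end{enumerate}
The segment meets only finitely many walls. So after finitely many flops we arrive at $\alpha_1$.
\end{proof}

\section{Remarks on the scope of the results}
\subsection{Example showing that the spanning condition is needed}\label{sec:example}
Let $Y$ be Igusa's Calabi--Yau threefold, a free quotient of a product of three elliptic curves by $(\ZZ/2\ZZ)^2$ (see \cite{OS}). It contains no rational curves, so $\Sscr=\emptyset$ and $\Kscr=N$. We have $V=\bigotimes_{i=1}^3\CC[D_i]/(D_i^2)$ and $J=\bigotimes_i(1+t_iD_i)$. Thus $Y$ has an algebraic mirror, namely the exterior tensor cube of the standard weight one variation on a modular curve. The conclusions of Theorems \ref{th:positive} and \ref{th:rational} fail. Here $\ss$ contains $\mathfrak{sl}_2^{\oplus3}$, and the period vector does continue across the boundary of the product of upper half planes.

\subsection{Non-toric divisors and complete intersections}
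For a Batyrev hypersurface which is not favourable, Theorem \ref{th:iritani} only computes the $J$-function along the toric classes. This is the reason for the restriction in Corollary \ref{cor:toric}. The arguments outside \S\ref{sec:batyrev} apply equally to complete intersections, or to any other example, once Definition \ref{def:mirror} has been verified. The spanning condition can then be checked by computing finitely many invariants.

\subsection{Potent rays}\label{sec:potent}
In \cite{GHMMR} a ray is called \emph{potent} if it contains infinitely many elements of $\Gscr$. Potent rays lie in $\Mscr_\infty$. Our method only sees where $\sum_\beta n_\beta q^\beta$ converges, and therefore it cannot distinguish a potent ray from a sequence of classes whose directions converge. We do not know if $\Mscr_\infty$ is generated by potent rays.

\appendix
\section{Reminder on the birational geometry of Calabi--Yau threefolds}\label{sec:reminder}
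Let $Y$ be a Calabi--Yau threefold and let $\pi:Y\to\bar Y$ be the birational contraction of an extremal ray $R$ with primitive generator $\eta$. Following \cite{Wil92} one says that $R$ is of type I if $\pi$ is small, of type II if $\pi$ contracts a prime divisor $E$ to a point, and of type III if $\pi$ contracts a prime divisor $E$ onto a curve $C$. In \S\ref{sec:three} we used the following facts.
\begin{enumerate}
\item[(F1)] Let $R$ be of type I. Then the $n_{k\eta}$ are non-negative, almost all zero and not all zero. The flop $Y^+$ is a Calabi--Yau threefold \cite{Kol}, and its cubic form is
\[
D\mapsto D^3-\sum_kn_{k\eta}\pair D{k\eta}^3
\]
\cite[\S2]{Wil99}. One has $n_\beta(Y^+)=n_\beta(Y)$ for $\beta\notin\RR\eta$, and $n_\beta(Y^+)=n_{-\beta}(Y)$ for $\beta\in\RR\eta$ \cite{LR}.
\item[(F2)] Let $R$ be of type II. Then $-E|E$ is ample, so that $E^3>0$ and $\pair E\eta<0$. A class $\alpha\in\eta^\perp$ is pulled back from $\bar Y$, so that $\alpha^2E=\alpha E^2=0$.
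\item[(F3)] Let $R$ be of type III, with ruling $\gamma$ of genus $g$. Then $n_\gamma=2g-2$, and $n_{k\gamma}=0$ for $k\ge2$.
\item[(F4)] Every minimal model of $Y$ is obtained from $Y$ by finitely many flops, and $\Mov(Y)$ is the closure of the union of their ample cones \cite{Kaw88,Kol}.
\end{enumerate}
In type III the curve $C$ is smooth, $E\to C$ is a conic bundle, and $n_\gamma=2g-2$ \cite[\S3, Theorem 4.1]{Wil99}. The vanishing of $n_{k\gamma}$ is not spelled out in loc.\ cit.\ for $g=0$, so we indicate how it follows from known results.

The invariant $n_\beta$ is the virtual number of stable one-dimensional sheaves on $Y$ with class $\beta$ and Euler characteristic one. This was conjectured by Katz \cite{Katz}. By \cite[\S6]{Toda} it holds as soon as the stable pairs series has the Gopakumar--Vafa form with these invariants, and that follows from \cite{Par} together with \cite{IP,DIW}. So it suffices to show that no such sheaf $Q$ has class $k\gamma$ with $k\ge2$.

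Since $\chi(Q)=1$, the sheaf $Q$ has a non-zero section. Let $\Oscr_Z\subset Q$ be its image. The curve $Z$ is contracted by $\pi$. We have $H^1(\Oscr_Z)=0$, because $R^1\pi_*\Oscr_Y=0$ and the fibres of $\pi$ have dimension at most one. Thus $\chi(\Oscr_Z)\ge1$, and stability forces $Q=\Oscr_Z$. In particular $H^0(\Oscr_Z)=\CC$, so $Z$ is contained in a scheme-theoretic fibre of $\pi$. As $\pi$ is the blowup of $C$, with exceptional divisor $E$, this is a fibre of the conic bundle $E\to C$. It has class $\gamma$, and therefore $k\le1$.

\end{document}
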